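# Convex biassociahedra and the minimal model of the bialgebra PROP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit convex polytopes $\mathsf B_{m,n}$ of dimension $m+n-3$ whose facets are the terms of the differential in a minimal model of the PROP of bialgebras. This proves a conjecture of Markl. Every face is combinatorially a product of members of the same family. The polytopes generate a topological PROP with contractible components, so they resolve the bialgebra PROP in spaces and over every commutative ring. We obtain a closed formula, with signs, for all the axioms of an $A_\infty$-bialgebra. The same construction gives convex bimultiplihedra and the corresponding results for morphisms.

## 1. Introduction

### The problem and earlier work

A *bialgebra* has an associative product $\mu$ and a coassociative coproduct $\Delta$ that is an algebra map. As in [M1, SU1], no unit or counit is assumed. Stasheff's associahedra are convex polytopes whose faces are products of associahedra, and their cellular chains form the minimal model of the associative operad. The problem is to do the same for bialgebras.

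Markl [M1] proved that in characteristic zero the bialgebra PROP has a minimal model with one generator $\xi_{m,n}$ of degree $m+n-3$, having $m$ inputs and $n$ outputs, for all $m,n\ge1$ with $m+n\ge3$. Its differential is obtained by a perturbation argument and depends on choices. He computed it for $m+n\le6$. He conjectured [M1, Conjecture 31] that there are convex $(m+n-3)$-dimensional polyhedra such that $\partial\xi_{m,n}$ is the sum of their facets. Further parts of the differential are described in [MeV].

Saneblidze and Umble [SU1] introduced biassociahedra $KK_{n,m}$ as cell complexes, by subdividing faces of permutahedra and passing to a quotient. They conjectured that the PROP enveloping their cellular chains is the minimal resolution [SU1, §6]. They completed the construction and treated bimultiplihedra in [SU2].

Markl [M3] isolated coarser "step-one" biassociahedra, which Chapoton and Pilaud [CP] realized as convex polytopes. The faces of these are fibre products rather than products, so they do not define a differential on the free PROP. Resolving the fibre products calls for diagonals of associahedra, which cannot be coassociative [MS]. Cazassus, Hock and Mazuir [CHM, §1.2] record convex realization of the resolved biassociahedra as open. I know of no later solution.

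### Conventions

A *graph* is a finite directed graph without directed cycles, with input and output legs. The inputs, the outputs, and the incoming and outgoing edges at each vertex are linearly ordered. A vertex $v$ has $m_v\ge1$ incoming and $n_v\ge1$ outgoing edges, and degree $d_v=m_v+n_v-3\ge0$. Put $|G|=\sum_v d_v$. The *genus* of a graph is its first Betti number.

Graphs have no nontrivial automorphisms, and we identify isomorphic ones. They index a basis of the free PROP on the $\xi_{m,n}$. Numbering the vertices fixes the sign of a basis element by the Koszul rule. We write $G\circ(G_v)$ for the result of substituting a graph $G_v$ for each vertex $v$.

### The polytopes

Write $s_+=\max(s,0)$. Given $u=(x_1^1,\dots,x_{m-1}^1,y_1^1,\dots,y_{n-1}^1)\in\mathbb R^{m+n-2}$, define for $1\le i<m$ and $1\le j<n$

$$x_i^{j+1}=x_i^j+a_{ij}\,(x_i^j-y_j^i)_+,\qquad y_j^{i+1}=y_j^i-b_{ij}\,(x_i^j-y_j^i)_+ .\tag{1}$$

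The constants $a_{11},b_{11},a_{12},b_{12},\dots$, listed in lexicographic order of $(i,j)$, are $2^{-1},2^{-2},2^{-4},2^{-8},\dots$.

By induction, each $x_i^j$ is a convex function of $u$ and each $y_j^i$ is concave. Therefore

$$f(u)=\sum_{i<m,\ j<n}(x_i^j-y_j^i)_+\;+\sum_{j\le n}\ \sum_{i<k<m}\max(x_i^j,\dots,x_k^j)\;-\sum_{i\le m}\ \sum_{j<l<n}\min(y_j^i,\dots,y_l^i)\tag{2}$$

is convex, piecewise linear and positively homogeneous. Let $\mathsf B_{m,n}$ be the polytope with support function $f$. Let $\mathsf J_{m,n}$ be the polytope with support function

$$f+\sum_{i<m,\ j\le n}(x_i^j)_++\sum_{j<n,\ i\le m}(-y_j^i)_+ .\tag{3}$$

For $n=1$, the polytope $\mathsf B_{m,1}$ is a translate of Loday's associahedron [L].

### Results

**Theorem A.** *The convex polytope $\mathsf B_{m,n}$ has dimension $m+n-3$. Its nonempty faces $F_G$ are labelled by distinct graphs $G$ with $m$ inputs and $n$ outputs, called face graphs. The whole polytope is labelled by the corolla. For every face graph $G$, substitution $(G_v)\mapsto G\circ(G_v)$ is an isomorphism from the face poset of $\prod_v\mathsf B_{m_v,n_v}$ onto that of $F_G$.*

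**Theorem B.** *The $\mathsf B_{m,n}$ generate a cellular topological PROP $\mathcal K$. Its cellular chains are the free PROP on the $\xi_{m,n}$, with $\partial\xi_{m,n}$ the oriented sum of the facets of $\mathsf B_{m,n}$. Every component of $\mathcal K$ is contractible, and $\pi_0\mathcal K$ is the bialgebra PROP in sets. Hence $C_*(\mathcal K;R)$ is a minimal model of the bialgebra PROP over every commutative ring $R$.*

**Theorem C.** *The differential is*

$$\partial\xi_{m,n}=\sum_G\sigma(G)\,\operatorname{sgn}(\pi_G)\,(-1)^{\sum_k k\,d_{v_k}}\;G .\tag{4}$$

*The sum is over the grid graphs (§2) of any genus $g$ having $2g+2$ vertices $v_1,\dots,v_{2g+2}$. Here $\pi_G$ is an explicit permutation (§2), and $\sigma(G)\in\{0,\pm1\}$ is read off from explicit determinants (§6).*

**Theorem D.** *For $m,n\ge1$, the polytope $\mathsf J_{m,n}$ has dimension $m+n-2$. Its faces are labelled by two-coloured graphs, and substitution identifies their face posets with those of products of $\mathsf B$'s and $\mathsf J$'s. The two families generate a two-coloured cellular PROP with contractible components. Its chains are a minimal model, over every commutative ring, of the PROP of morphisms of bialgebras. The differential is given by (4) and (8).*

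Theorems A and B prove Markl's conjecture. Formula (4) also supplies the input needed in his formula [M2] for the $L_\infty$-structure on the Gerstenhaber–Schack complex. The differential of a minimal model is not unique, and I do not claim that $\mathsf B_{m,n}$ is combinatorially isomorphic to $KK_{n,m}$ in all arities. The proofs use no results of [M1, SU1, SU2].

### The idea

Think of $x_i^j$ as the time at which inputs $i$ and $i+1$ are multiplied on their way to output $j$. Dually, $y_j^i$ is the time at which outputs $j$ and $j+1$ separate, as seen from input $i$. If these times do not depend on the upper index, one gets the pairs of trees with heights used in [M3, CP, CHM].

Rule (1) displaces the copies of a product when a coproduct has separated them, and dually. It is a nonlinear form of the generic displacement that produces diagonals of polytopes [FS, MTTV]. Because the rule is local, it reproduces itself at each vertex of a graph. This takes the place of coassociativity of a diagonal.

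The collapse in §5 is a geometric form of the $\frac12$PROP method of Kontsevich, Markl and Voronov [M1, MV]. The paintings in §7 follow those used for multiplihedra [F, CP].

## 2. Arrays and graphs

Fix $m,n$ with $m+n\ge3$. Consider the grid with *sites* $[m]\times[n]$. The *bond* $x_i^j$ joins $(i,j)$ to $(i+1,j)$, and the bond $y_j^i$ joins $(i,j)$ to $(i,j+1)$. An *array* assigns a real label to each bond. We use the same symbol for a bond and its label.

A square $c=(i,j)$ has incoming sides $x_c=x_i^j$, $y_c=y_j^i$ and outgoing sides $x'_c=x_i^{j+1}$, $y'_c=y_j^{i+1}$. The bonds $x_i^1$ and $y_j^1$ are *initial*. Every other bond is an outgoing side of exactly one square. We order the bonds as follows: first the initial bonds, as in $u$, and then $x'_c,y'_c$ in lexicographic order of $c$.

An array is *admissible* if every square is of one of two kinds:

- *closed*: $x_c=x'_c\le y_c=y'_c$;
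- *open*: $\max(y_c,y'_c)<\min(x_c,x'_c)$.

At time $\tau\in\mathbb R$, an $x$-bond is *active* if its label is $\le\tau$, and a $y$-bond is active if its label is $\ge\tau$.

**Lemma 1.** *For an admissible array and any time, each component of the sites under the active bonds is a rectangle $I\times J$. All its bonds are active and all its squares are closed.*

*Proof.* If two adjacent sides of a square are active, then one of its $x$-labels is at most one of its $y$-labels. So the square is closed and all four sides are active. Take a maximal rectangle in the component all of whose bonds are active. If an active bond left it, completing squares along that side would enlarge it. ∎

We now record how the components change with time. For $\tau\ll0$ they are the sets $\{i\}\times[n]$, which we call inputs. For $\tau\gg0$ they are the sets $[m]\times\{j\}$, which we call outputs.

Let $I\times J$ be a component at time $\tau$. Inside it, $x_i^j$ does not depend on $j$ and $y_j^i$ does not depend on $i$. So its bonds with label exactly $\tau$ form complete *cuts* $\{x_i^j:j\in J\}$ or $\{y_j^i:i\in I\}$. The cuts divide $I$ into consecutive intervals $I_1,\dots,I_p$ and $J$ into $J_1,\dots,J_q$. Just before $\tau$ the components inside $I\times J$ are the $I_\alpha\times J$. Just after $\tau$ they are the $I\times J_\beta$.

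If there is at least one cut, we record a vertex $v$ with these $p$ incoming and $q$ outgoing edges, and put $R_v=I\times J$. Between such events a component persists as an edge. This defines the graph $\Gamma(h)$ of an admissible array $h$. Graphs obtained in this way are *grid graphs*. There are finitely many for each $(m,n)$, since only the relative order of the labels matters.

Each bond $e$ lies in a cut of exactly one vertex $v(e)$. We say that $e$ *belongs* to $v(e)$. Opposite sides of a square lie in the same cut exactly when the square is closed.

A *height function* on a graph is a real function on its vertices that strictly increases along internal edges. The *pattern* of an array consists of the signs of all $x_c-y_c$, together with the sets of positions attaining each maximum and minimum in (2).

**Lemma 2.** *Let $G=\Gamma(h)$.*

(a) *There is exactly one directed path from each input to each output. The graph $G$ determines, and is determined by, the rectangles $R_v$ with their cuts.*

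(b) *The admissible arrays with graph $G$ are exactly the arrays $e\mapsto t_{v(e)}$, where $t$ is a height function on $G$.*

(c) *Two admissible arrays have the same graph if and only if they have the same pattern.*

*Proof.* (a) By induction along $G$, an edge $I\times J$ is reached from exactly the inputs in $I$ and reaches exactly the outputs in $J$. So $G$ determines all rectangles and cuts. Also, the only path from input $i$ to output $j$ is the one followed by the site $(i,j)$.

Along this path $I$ grows and $J$ shrinks, and at each vertex one of them changes. So no rectangle labels two edges. We can therefore recover $G$ by matching the outgoing and incoming rectangles of its vertices.

(b) An array with graph $G$ has the stated form, with $t_v$ the time of $v$. Conversely, let $t$ be a height function and put $h'(e)=t_{v(e)}$.

The path of a site $s$ contains every vertex $v$ with $s\in R_v$. In particular it contains $v(e)$ for every bond $e$ at $s$. All height functions order the vertices of a directed path in the same way. Hence adjacent sides of a square compare in the same way in $h$ and $h'$. Opposite sides of a closed square remain equal. So $h'$ is admissible.

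For the same reason, every bond with an endpoint in $R_v$ compares with the time of $v$ in the same way in both arrays. So $R_v$ is a component for $h'$ at time $t_v$, with the same cuts. These cuts exhaust the bonds, and (a) gives $\Gamma(h')=G$.

(c) We have just seen that $G$ determines the sign of $x_c-y_c$. Suppose $\max(x_i^j,\dots,x_k^j)$ is attained at $e$. Then all these bonds lie in $R_{v(e)}$, so $G$ determines their comparisons with $e$. Minima are dual. Thus $G$ determines the pattern.

Conversely, let $e=x_i^j$ and $R_{v(e)}=I\times J$. The interval $I$ is spanned by the maximal run of bonds $x_k^j\le x_i^j$ around $e$, and it is cut where equality holds. The interval $J$ is spanned by the maximal run of closed squares $(i,l)$ extending from $e$ in both directions, and it is cut where $x_c=y_c$. All this is read off from the pattern. The case of a $y$-bond is dual. Now apply (a). ∎

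The *first bond* of a cut is the one with the smallest upper index. The first bonds are exactly the initial bonds and the outgoing sides of open squares. If $G$ has $V$ vertices and $g$ open squares, counting cuts gives $\sum_v(m_v+n_v-2)=m+n-2+2g$. Equivalently,

$$|G|=m+n-2+2g-V.\tag{5}$$

The sum $\sum_v(m_v+n_v)$ is $m+n$ plus twice the number of internal edges, and $G$ is connected. It follows that **$g$ is the genus of $G$**.

Given a numbering of the vertices, list the first bonds vertex by vertex. At each vertex, list the $x$-cuts in increasing order and then the $y$-cuts in increasing order. Let $\pi_G$ be the permutation that sorts this list into the order on bonds.

## 3. The normal fan

We allow more general constants in (1). Write them in order as $\varepsilon_1,\varepsilon_2,\dots$, and call them *lacunary* if

$$0<\varepsilon_k\le\tfrac12\,\varepsilon_1\cdots\varepsilon_{k-1}\qquad\text{for all }k.$$

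The constants of §1 are lacunary. So is every subsequence of a lacunary sequence. The set of lacunary sequences of a given length is connected and has nonempty interior.

An array satisfying (1) is a *solution*. There is exactly one solution $h(u)$ with initial labels $u$, and it is admissible. The map $u\mapsto h(u)$ is continuous and piecewise linear. It commutes with positive scaling and with adding a constant to all labels. Put

$$C_G=\{u:\Gamma(h(u))=G\},$$

and call $G$ a *face graph* if $C_G\ne\emptyset$.

For a grid graph $G$ and any array, define two *defects* at each square $c$ that is open for $G$:

$$x'_c-x_c-a_c(x_c-y_c),\qquad y'_c-y_c+b_c(x_c-y_c).\tag{6}$$

Order them as the bonds $x'_c,y'_c$ are ordered. Evaluating the defects on the array $e\mapsto t_{v(e)}$ gives a linear map

$$M_G:\mathbb R^V\to\mathbb R^{2g}.$$

By Lemma 2(b), solutions with graph $G$ correspond to height functions in $\ker M_G$. Taking initial labels is a linear map on $\ker M_G$. It is injective, because the remaining labels are determined recursively. Hence a nonempty $C_G$ is a relatively open convex cone of dimension $\dim\ker M_G$, and $h(u)$ is linear on it.

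**Proposition 3.** *The nonempty $C_G$ are the relatively open cones of the normal fan of $\mathsf B_{m,n}$.*

*Proof.* We use one fact twice. If a maximum $\phi=\max_p\phi_p$ of convex functions is linear on a relatively open convex set, then the set of indices attaining the maximum is constant there. Indeed, $\phi_p-\phi$ is convex and nonpositive, so if it vanishes at one point it vanishes identically.

On $C_G$ the labels are linear and the pattern is constant, so $f$ is linear. Now $f$ is the maximum of the linear functions given by the vertices of $\mathsf B_{m,n}$. By the fact, $C_G$ lies in one relatively open normal cone.

Conversely, $f$ is linear on a relatively open normal cone, so each convex summand of (2) is linear there. Each summand is a maximum of convex functions: of $x_c-y_c$ and $0$, of some $x$-labels, or of the negatives of some $y$-labels. By the fact, the pattern is constant on the cone. By Lemma 2(c), so is the graph. ∎

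**Proposition 4.** *The set of face graphs is the same for all lacunary constants. For every face graph $G$, the map $M_G$ is onto.*

*Proof.* Let $A$ be the matrix whose rows are the rows of $M_G$, the vectors $\mathbf e_w-\mathbf e_v$ for internal edges $v\to w$, and all coordinate vectors $\mathbf e_v$. Each row of $M_G$ has the form $r+\varepsilon_kr'$, where $r$ and $r'$ are differences of coordinate vectors. Different rows involve different $k$.

Every minor of $A$ is therefore a sum $\sum_S c_S\prod_{k\in S}\varepsilon_k$ over sets $S$. Each $c_S$ is the determinant of a matrix with at most one $1$ and at most one $-1$ in each row and no other nonzero entries. So $c_S\in\{0,\pm1\}$.

Order the sets $S$ by $\sum_{k\in S}2^k$. Lacunarity says that each monomial is at most half the preceding one. So the minor has the sign of its first nonzero coefficient, whatever the lacunary constants are.

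The signs of the minors determine the rank of $M_G$. They also determine which sign vectors occur for $At$ with $t\in\mathbb R^V$, since a chirotope determines its oriented matroid [BLSWZ, §3.5]. In particular they determine whether $\ker M_G$ contains a height function. This proves the first claim.

It now suffices to prove surjectivity for one lacunary sequence. On the open cone of height functions, consider the smooth map to $\mathbb R^{2g}$

$$\Phi(t)=\left(\frac{x'_c-x_c}{x_c-y_c},\ \frac{y_c-y'_c}{x_c-y_c}\right)_{c\text{ open}} .$$

Its fibre over $(a_c,b_c)_c$ is the set of height functions in $\ker M_G$, which is nonempty. On this fibre, $d\Phi$ equals $M_G$ up to nonzero row factors. By Sard's theorem, some lacunary sequence gives a regular value of $\Phi$. For that sequence $M_G$ is onto. ∎

Let $F_G$ be the face with normal cone $C_G$. Then $\dim C_G=V-2g$, so (5) gives $\dim F_G=|G|$. The graph of $u=0$ is the corolla. It therefore labels the whole polytope, which has dimension $m+n-3$.

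## 4. Faces are products

Fix a face graph $G$. The squares with $x_c=y_c$ are exactly the crossings of an $x$-cut and a $y$-cut of a single vertex. For a given $v$, these crossings correspond, in order, to the squares of the *small grid* $[m_v]\times[n_v]$. Give the small grid the constants of these squares. They are lacunary, so by Proposition 4 they produce the usual face graphs of type $(m_v,n_v)$.

Let $Z=\prod_v\mathbb R^{m_v+n_v-2}$. For $z=(z_v)\in Z$, define an array $h[z]$ on the large grid as follows. Solve (1) on each small grid with initial labels $z_v$. If $x_i^j$ lies in the $\alpha$-th $x$-cut of $v$ and $j\in J_\beta$, give it the small label $x_\alpha^\beta$. Treat the $y$-bonds dually.

Equivalently, $h[z]$ is computed by running through the bonds in order:

- On first bonds, the labels are the coordinates of $z$.
- At a square where $G$ has $x_c<y_c$, the incoming labels are copied to the opposite sides.
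- At a square where $G$ has $x_c=y_c$, rule (1) is applied.

Let $u(z)$ be the initial labels of $h[z]$, and let $E(z)\in\mathbb R^{2g}$ be its defects (6). Each defect is one coordinate of $z$ minus a continuous piecewise linear function of earlier coordinates, in the order on bonds. Hence

$$\Psi=(u,E):Z\longrightarrow\mathbb R^{m+n-2}\times\mathbb R^{2g}$$

is a homeomorphism, triangular after reordering coordinates. Its degree is $\operatorname{sgn}\pi_G$.

Let $N_v\subset\mathbb R^{m_v+n_v-2}$ be the subspace with coordinate sum zero. Write $z_v=t_v\mathbf 1+\bar z_v$ with $\bar z_v\in N_v$. Since small solutions commute with adding constants,

$$E(z)=M_Gt+E(\bar z).\tag{7}$$

Choose a linear right inverse $S$ of $M_G$, using Proposition 4. By (7), the equation $E(z)=0$ says that $t=k-SE(\bar z)$ for some $k\in\ker M_G$. Composing this parametrization of $E^{-1}(0)$ with $u$ gives a homeomorphism

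$$\theta:\ker M_G\times\prod_vN_v\longrightarrow\mathbb R^{m+n-2}.$$

**Proposition 5.** *Let $k^0\in\ker M_G$ be a height function. For $(k,\bar z)$ near $(k^0,0)$, the graph of $h(\theta(k,\bar z))$ is $G\circ(G_v)$, where $G_v$ is the graph of the small solution with initial labels $\bar z_v$.*

*Proof.* The corresponding array $h[z]$ is close to the solution $e\mapsto k^0_{v(e)}$. So all strict inequalities between labels of that solution persist. Rule (1) then holds for $h[z]$ at every square: by construction at the squares closed for $G$, and because $E(z)=0$ at the open ones. Thus $h[z]=h(\theta(k,\bar z))$.

At times away from the values $k_v^0$, the active bonds are unchanged. At times near $k^0_v$, the bonds leaving $R_v$ are inactive, and the bonds inside each block $I_\alpha\times J_\beta$ are active. The other bonds of $R_v$ carry the labels of the small solution. So the components inside $R_v$ evolve exactly as in the small grid, with each site replaced by its block. This replaces $v$ by $G_v$. ∎

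**Proof of Theorem A.** We have $F_H\subseteq F_G$ if and only if $C_H$ meets every neighbourhood of a given point of $C_G$. The small cones are invariant under scaling, so every family $(G_v)$ of face graphs occurs with $\bar z$ arbitrarily small. By Proposition 5, the faces of $F_G$ are therefore labelled by exactly the graphs $G\circ(G_v)$, with the $G_v$ face graphs.

The graph $H=G\circ(G_v)$ determines the family. Indeed, the vertices coming from $G_v$ are those whose bonds belong to $v$ in $G$. Their rectangles and cuts determine $G_v$ by Lemma 2(a).

It remains to compare the orders. Let $H'=G\circ(G'_v)$. By the first paragraph applied to $H$, we have $F_{H'}\subseteq F_H$ exactly when $H'=H\circ(K_w)$ for some face graphs $K_w$. By associativity of substitution and the injectivity just proved, this says that $G'_v=G_v\circ(K_w)_{w\in G_v}$ for all $v$. That is the condition $F_{G'_v}\subseteq F_{G_v}$ for all $v$. ∎

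## 5. The resolution

### The topological PROP

Let $\mathcal G(m,n)$ be the category whose objects are all graphs with $m$ inputs and $n$ outputs, connected or not. A morphism $H\to G$ is a family of face graphs $(G_v)$ with $H=G\circ(G_v)$. By Theorem A, iterated substitution defines composition. Grafting and disjoint union of graphs make $\mathcal G$ a PROP in categories. So the classifying spaces $\mathcal K(m,n)$ form a topological PROP.

By Theorem A, the slice category over $G$ is the poset of nonempty faces of $\prod_v\mathsf B_{m_v,n_v}$. Its classifying space is that polytope, barycentrically subdivided. The simplices not in the boundary correspond bijectively to the nondegenerate simplices of $\mathcal K$ with last vertex $G$.

Thus $\mathcal K$ is a CW complex with one cell $\prod_v\mathsf B_{m_v,n_v}$ for each graph $G$. The face $(G_v)$ of this cell is attached as the cell $G\circ(G_v)$. The PROP operations take products of cells to cells. So $C_*(\mathcal K)$ is the free PROP on the $\xi_{m,n}$, its differential is a derivation, and $\partial\xi_{m,n}$ is the oriented sum of facets. By (5), a facet graph has $2g+2\ge2$ vertices, so the differential is decomposable.

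The 0-cells are the graphs built from $\mu=\xi_{2,1}$ and $\Delta=\xi_{1,2}$. The intervals $\mathsf B_{3,1}$, $\mathsf B_{1,3}$ and $\mathsf B_{2,2}$ join the two sides of the three bialgebra axioms. Hence $\pi_0\mathcal K$ is the bialgebra PROP in sets. To prove Theorem B, it remains to show that the components are contractible.

### Thin edges

Call an internal edge *thin* if it is the only output of its source or the only input of its target. Call it *central* if it is both. A thin edge can be contracted, splicing the orders at its ends. No directed cycle appears, because there is no other directed path from its source to its target.

Contraction does not change whether another edge is a sole output or a sole input. To see this, suppose we contract the only output $v\to w$ of $v$. Then $m_v\ge2$. The new vertex has the outputs of $w$. None of its inputs is a sole input, either before or after the contraction. The other case is dual.

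Contracting all thin edges of $G$ therefore gives a well-defined graph $\bar G$ without thin edges, its *reduction*. Call a graph whose reduction is a standard corolla a *half-tree*. Then $G$ is uniquely of the form $\bar G\circ(T_v)$ with half-trees $T_v$, and every such substitution has reduction $\bar G$.

**Lemma 6.** *The face graphs of genus zero are exactly the half-trees.*

*Proof.* Let $G$ be a face graph that is a tree. Suppose an edge $v\to w$ is not thin. After its removal, the side of $v$ contains an output leg and the side of $w$ contains an input leg. No directed path of $G$ joins that input to that output, contrary to Lemma 2(a). So all internal edges are thin. At every vertex, the edges are ordered as their intervals of legs are, and contraction preserves this. So the reduction is the standard corolla.

Conversely, take $u$ equal to zero except that $x_i^1=-1$ on an interval of indices, or except that $y_j^1=1$ on an interval of indices. All squares are then closed, and these choices give all half-trees with two vertices. Every half-tree is obtained by repeatedly substituting these. By Theorem A it is a face graph. ∎

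A vertex is *mixed* if $m_v,n_v\ge2$. A *core* is a mixed vertex, or a central edge together with its ends. Contracting a central edge turns it into a mixed vertex. Contracting any other thin edge preserves the cores. So the cores of $G$ correspond bijectively to the mixed vertices of $\bar G$.

### The collapse

By Lemma 2(a), substituting face graphs preserves the number $P$ of directed paths from inputs to outputs. Unfolding a graph into its forest of paths gives $\sum_v(n_v-1)\le P$, and dually $\sum_v(m_v-1)\le P$. So $V\le2P$, and each component of $\mathcal K$ is a finite complex.

In each reduced graph that has a mixed vertex, choose one. Every graph with that reduction then has a distinguished core. These graphs fall into pairs $\{G^{\rm v},G^{\rm e}\}$. In $G^{\rm e}$ the distinguished core is a central edge, and $G^{\rm v}$ is obtained by contracting it. Order the pairs by increasing genus, then by increasing number of vertices of $G^{\rm v}$, breaking ties arbitrarily.

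Suppose that a member of the pair $\{G^{\rm v},G^{\rm e}\}$ is a face of a cell $H$ outside the pair. We claim that $H$ lies in an earlier pair. There are two cases.

- Some substituted graph has positive genus. Then its grid has a square, so $H$ has a mixed vertex and lies in a pair. That pair has smaller genus.
- All substituted graphs have genus zero. By Lemma 6, $H$ is obtained by contracting thin edges, so it has the same reduction and genus. Then $H^{\rm v}$ is a proper contraction of $G^{\rm v}$ and has fewer vertices.

Also, $G^{\rm e}$ occurs exactly once as a face of $G^{\rm v}$. Such an occurrence is the contraction of one thin edge, and contracting any edge other than the distinguished one leaves the distinguished core an edge.

Once the earlier pairs have been removed, $G^{\rm e}$ is thus a free facet of $G^{\rm v}$. So all pairs can be removed, in order, by elementary collapses.

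What remains are the graphs whose reduction $\bar G$ has no mixed vertex. For such a $\bar G$, all face graphs at its vertices are half-trees. The cells with reduction $\bar G$ are therefore exactly the faces of $\prod_{v\in\bar G}\mathsf B_{m_v,n_v}$, each occurring once. So $\mathcal K$ deformation retracts onto a disjoint union of convex polytopes. This proves Theorem B. ∎

## 6. The formula for the differential

Orient $N=\mathbf 1^\perp$ so that $\mathbb R^{m+n-2}=\mathbb R\mathbf 1\oplus N$ has its standard orientation. This orients $\mathsf B_{m,n}$, which is parallel to $N$. Boundaries are oriented with the outward normal first.

Let $G$ be a grid graph of genus $g$ with $V=2g+2$ numbered vertices. For an internal edge $v\to w$, put

$$\delta_G(v,w)=\det\begin{pmatrix}M_G\\ \mathbf e_v\\ \mathbf e_w\end{pmatrix}.$$

Set $\sigma(G)=1$ if all these determinants are positive, $\sigma(G)=-1$ if all are negative, and $\sigma(G)=0$ otherwise.

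**Proof of Theorem C.** By (5), the facet graphs are the face graphs with $V=2g+2$. If $M_G$ is not onto, then $\sigma(G)=0$ and $G$ is not a face graph. Otherwise, let $\mathbf 1,\rho$ be a basis of $\ker M_G$, and let $S$ be a right inverse of $M_G$. Multiplying matrices gives

$$\delta_G(v,w)\,\det(\mathbf 1,\rho,S)=\rho_w-\rho_v .$$

Thus $\sigma(G)\ne0$ exactly when one of $\pm\rho$ is a height function, that is, when $G$ labels a facet. In that case take $\rho$ to be a height function. Then $\sigma(G)=\operatorname{sgn}\det(\mathbf 1,\rho,S)$.

An orientation of a polytope, or of its normal fan, is determined by the sign of one complete flag. These signs do not depend on the lacunary constants, since the constants form a connected set and the cones vary continuously by Proposition 4. The map $\theta$ matches cones according to the isomorphism of Theorem A. So the incidence sign of $F_G$, with its product orientation, is the degree of

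$$(\alpha,\beta,\bar z)\longmapsto\theta(\alpha\mathbf 1+\beta\rho,\ \bar z).$$

Here $\alpha$ translates along $\mathbf 1$, and $\beta$ runs along the outward normal ray.

To compute this degree, change coordinates on $Z$ in three steps.

1. Reorder $\prod_v(\mathbb R\mathbf 1\oplus N_v)$ as $\mathbb R^V\times\prod_vN_v$. The sign is $(-1)^{\sum_k(V-k)d_{v_k}}=(-1)^{\sum_kk\,d_{v_k}}$, because $V$ is even.
2. Write $t=\alpha\mathbf 1+\beta\rho+Sr$ with $r\in\mathbb R^{2g}$. The sign is $\sigma(G)$.
3. Move $r$ past $\bar z$ and replace it by $r'=r+E(\bar z)$. This preserves orientation, because $2g$ is even.

By (7), in the coordinates $(\alpha,\beta,\bar z,r')$ the last component of $\Psi$ is $r'$. Its restriction to $r'=0$ is the map displayed above. Since $\Psi$ has degree $\operatorname{sgn}\pi_G$, formula (4) follows. ∎

**Examples.** Write $\frac{A_1\cdots A_q}{D_1\cdots D_p}$ for the *fraction* [M1] in which output $\beta$ of $D_\alpha$ feeds input $\alpha$ of $A_\beta$. Put $\lambda=\mu(\mu\otimes1)$ and $\varrho=\mu(1\otimes\mu)$. Formula (4) gives $\partial\xi_{3,1}=\lambda-\varrho$, $\ \partial\xi_{2,2}=\Delta\mu-\frac{\mu\ \mu}{\Delta\ \Delta}$, and

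$$\partial\xi_{3,2}=-\Delta\xi_{3,1}+\xi_{2,2}(\mu\otimes1)-\xi_{2,2}(1\otimes\mu)+\frac{\mu\ \ \mu}{\xi_{2,2}\ \Delta}-\frac{\mu\ \ \mu}{\Delta\ \xi_{2,2}}+\frac{\xi_{3,1}\ \ \varrho}{\Delta\,\Delta\,\Delta}+\frac{\lambda\ \ \xi_{3,1}}{\Delta\,\Delta\,\Delta}.$$

Normalizing $y_1^1=0$, the seven normal rays are spanned, in this order, by

$$(x_1^1,x_2^1)=(-1,-1),\ (-1,0),\ (0,-1),\ (0,1),\ (4,-1),\ (1,1),\ (68,95).$$

This is the heptagon of [M1, SU1].

**The form of the differential.** Markl's differentials are sums of half-trees and of iterated fractions of positive genus. Ours has the same form, because every face graph is an iterated fraction.

To see this, take all constants very small, as Proposition 4 allows. For nonconstant $u$, choose $\tau$ in the middle of the largest gap between its coordinates. Each family $x_i^\bullet$ or $y_j^\bullet$ then lies entirely on one side of $\tau$. So the components at time $\tau$ form a product partition $\{I_\alpha\times J_\beta\}$, and cutting the graph there writes it as a fraction. For a lower piece, restrict to $I_\alpha\times[n]$ and contract the $y$-bonds with labels above $\tau$. The squares contracted are closed, so the result is a solution on a smaller grid whose graph is that piece. The upper pieces are dual, and the claim follows by induction.

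## 7. Morphisms

A *painting* of a graph is a map $p$ from its vertices to $\{-,0,+\}$ and from its legs to $\{-,+\}$. It must weakly increase along all edges, and no edge may join two vertices painted $0$. When the inputs are painted $-$ and the outputs $+$, the paintings are exactly the sign vectors of height functions.

Painted graphs index the basis of the free two-coloured PROP on generators $\xi^-_{m,n}$, $\xi^+_{m,n}$ and $\varphi_{m,n}$. Here $\varphi_{m,n}$ has degree $m+n-2$, inputs of colour $-$ and outputs of colour $+$. A vertex painted $0$ stands for a $\varphi$, and one inserts $\varphi_{1,1}$ on each edge from $-$ to $+$. The polytope $\mathsf J_{1,1}$ is a point.

**Proof of Theorem D.**

*Faces.* Apply the proof of Proposition 3 to (3). The extra summands record the signs of all labels. So the relatively open normal cones of $\mathsf J_{m,n}$ are the nonempty sets $C_{G,p}\subset C_G$ on which the height function has sign vector $p$.

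Let $M'_G$ be $M_G$ with the columns of the $0$-vertices deleted. The matrix $A$ in Proposition 4 includes the rows $\mathbf e_v$. So nonemptiness of $C_{G,p}$ and the rank of $M'_G$ do not depend on the lacunary constants. Apply Sard's theorem to $\Phi$ on the cone of height functions with sign vector $p$. This shows that $M'_G$ is onto whenever $C_{G,p}\ne\emptyset$. By (5), the corresponding face has dimension $|G|$ plus the number of $0$-vertices. For $u=0$ this is $m+n-2$.

In §4, now decompose $z_v=t_v\mathbf 1+\bar z_v$ only at vertices painted $\pm$. At $0$-vertices put $\bar z_v=z_v$. Then (7) holds with $M'_G$ in place of $M_G$, and we obtain $\theta$ as before. Near a point of $C_{G,p}$, the labels belonging to a $\pm$-vertex keep their sign. The labels belonging to a $0$-vertex are those of an arbitrary small solution near zero. So Proposition 5 and the proof of Theorem A identify the face poset of $(G,p)$ with that of

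$$\prod_{p(v)\ne0}\mathsf B_{m_v,n_v}\times\prod_{p(v)=0}\mathsf J_{m_v,n_v}.$$

*Signs.* Give $\mathsf J_{m,n}$ the standard orientation. A facet has $2g+1$ vertices painted $\pm$. For a painted grid graph with this property, put $\rho_v=\det\binom{M'_G}{\mathbf e_v}$ at those vertices and $\rho_v=0$ elsewhere. Let $\sigma(G,p)=\pm1$ if $\pm\rho$ is a height function with sign vector $p$, and let $\sigma(G,p)=0$ otherwise. Let $d'_l$ be the degree of the generator at $v_l$.

By Cramer's rule, $\rho$ spans $\ker M'_G$ when $M'_G$ is onto. The three coordinate changes of §6, without the coordinate $\alpha$, give

$$\partial\varphi_{m,n}=\sum_{(G,p)}\sigma(G,p)\,\operatorname{sgn}(\pi_G)\,(-1)^{\sum_{l<k,\ p(v_k)\ne0}d'_l}\;(G,p).\tag{8}$$

*The cellular PROP.* The construction of §5 gives a two-coloured cellular PROP with one cell for each painted graph. Its components are finite complexes. Its 1-cells impose the bialgebra axioms in each colour, and say that $\varphi_{1,1}$ commutes with $\mu$ and $\Delta$. So its $\pi_0$ is the PROP of bialgebra morphisms. It remains to prove that the components are contractible.

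*Removing cores.* Group the painted graphs with a distinguished core into classes. A class fixes the pair $\{G^{\rm v},G^{\rm e}\}$ and the paint outside the core. Order the classes first as in §5, and then by decreasing number of $0$-vertices outside the core.

Suppose a cell of one class is a face of a cell of another. Then the latter class is earlier. Either its underlying pair is earlier, by §5, or the pair is the same and some $0$ outside the core has been repainted $\pm$.

Within a class, denote a cell by the paint on its core, listing the source of a central edge first. There are three cases.

- Some vertex or leg feeding the core is not painted $-$. The class consists of $(+)$ and its facet $(+,+)$.
- Some vertex or leg fed by the core is not painted $+$. The class consists of $(-)$ and its facet $(-,-)$.
- Otherwise the class has eight cells. Their facet relations, each occurring once, are

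$$\begin{gathered}(0)>(-),\,(+),\,(-,0),\,(0,+);\qquad(-)>(-,-);\qquad(+)>(+,+);\\ (-,0)>(-,-),\,(-,+);\qquad(0,+)>(-,+),\,(+,+).\end{gathered}$$

In the first two cases one elementary collapse removes the class. In the third, collapse $(0)$ through $(-,0)$, then $(0,+)$ through $(-,+)$, then $(-)$ through $(-,-)$, and finally $(+)$ through $(+,+)$.

*The remaining cells.* These form disjoint subcomplexes $X$, indexed by a reduction $\bar G$ without mixed vertices and the colours of its legs. Each $X$ is a subcomplex of the polytope $Q=\prod_{v\in\bar G}\mathsf J_{m_v,n_v}$. It consists of those families of painted trees whose paints are compatible along the edges and legs of $\bar G$.

A point in the space of the normal fan of $Q$ gives a tree with heights at each vertex of $\bar G$. The height of a tree vertex carrying an output is a maximum of coordinates. The height of one carrying an input is a minimum of coordinates. So the following conditions define an open convex cone $Y$:

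- Heights increase along the internal edges of $\bar G$.
- Heights are positive next to input legs painted $+$, and negative next to output legs painted $-$.

Suppose $X$ is nonempty. A face of $Q$ lies in $X$ exactly when its relatively open normal cone meets $Y$. Cover $Y$ by its intersections with the closed normal cones of the vertices of $Q$. This is a finite cover by relatively closed convex sets. A set of vertices spans a simplex of its nerve exactly when it lies in a face of $X$.

By the nerve theorem [B, §10], this simplicial complex is homotopy equivalent to $Y$. It is also homotopy equivalent to $X$: the cover of $X$ by its faces and the cover of the complex by the corresponding simplices have the same nerve, and all nonempty intersections are contractible. Since $Y$ is convex, $X$ is contractible. ∎
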